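\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vn}{\operatorname{VN}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\tto}{\mathrm{II}_1}

\title[Hyperbolic volume from fibre subfactors]{Hyperbolic volume from fibre subfactors of group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

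\begin{document}

\begin{abstract}
Let $M$ be a hyperbolic $3$-manifold of finite volume, with fundamental group $\Gamma$. Some finite cover of $M$ fibres over the circle; let $G\subset\Gamma$ be the fundamental group of the fibre. Then the inclusion of factors $\vn(G)\subset\vn(\Gamma)$ determines the volume of $M$, and hence determines $M$ up to finitely many possibilities. The invariant responsible is an entropy for automorphisms of tracial von Neumann algebras, obtained by counting orbits of matrix microstates. For an automorphism of a free group or a surface group, this entropy is minus the $L^2$-torsion of the mapping torus.
\end{abstract}

\maketitle

\section{Introduction}

For a countable group $\Gamma$, write $\vn(\Gamma)$ for the von Neumann algebra generated by the left translations of $\ell^2(\Gamma)$, and $\tau$ for its canonical trace. Each subgroup $G$ of $\Gamma$ gives a subalgebra $\vn(G)$. When $\Gamma$ is the fundamental group of a locally symmetric space $M$, one would like to know how much of the geometry of $M$ survives in $\vn(\Gamma)$, or in $\vn(\Gamma)$ together with the subalgebra defined by a submanifold. Robertson \cite{Rob} studied the subalgebras defined by maximal flat tori and showed how they reflect the rank of $M$, with Connes' rigidity conjecture in view.

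Two extreme cases have recently been settled. The conjecture fails for general groups with Property (T) (see \cite{Zh}), but the factor of a lattice with Property (T) determines the lattice up to commensurability \cite{OA1}. On the other hand, the factor of a closed hyperbolic surface is a free group factor \cite{Sh2}, and all free group factors are isomorphic \cite{OA2}, so that not even the area is remembered. Neither result applies to hyperbolic $3$-manifolds, which are the subject of this article.

Let $M$ be a complete hyperbolic $3$-manifold of finite volume, and let $\Gamma=\pi_1(M)$. Call a subgroup $G$ of $\Gamma$ a \emph{virtual fibre group} if it is the fundamental group of the fibre in an orientable finite cover of $M$ which fibres over the circle. Such subgroups always exist \cite{Ag,Wi}. By the results just quoted, $\vn(G)$ is the same $\tto$ factor for every $M$ and every $G$. Its position inside $\vn(\Gamma)$ nevertheless records the volume.

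\begin{theorem}\label{main}
For $i=1,2$, let $M_i$ be a hyperbolic $3$-manifold of finite volume, and let $G_i$ be a virtual fibre group in $\Gamma_i=\pi_1(M_i)$. Let $p$ be a nonzero projection in $\vn(G_1)$. If some isomorphism from $p\vn(\Gamma_1)p$ onto $\vn(\Gamma_2)$ carries $p\vn(G_1)p$ onto $\vn(G_2)$, then
$$\vol(M_1)=\tau(p)^2\vol(M_2).$$
\end{theorem}

Only finitely many hyperbolic $3$-manifolds have a given volume, by the J\o rgensen--Thurston theorem \cite[Chapter E]{BP}. Thus the case $p=1$ is a version of Mostow rigidity for the pair $\vn(G)\subset\vn(\Gamma)$, up to finite ambiguity. The case $M_1=M_2$ shows that the pair has trivial fundamental group, although that of $\vn(G)$ is $\bb R_{>0}$.

The proof rests on an entropy $h(\alpha)$, defined in Section \ref{sec:entropy} for every trace preserving automorphism $\alpha$ of a tracial von Neumann algebra. It measures the rate at which the number of distinguishable orbits of matrix microstates grows with time, and it depends only on the outer conjugacy class of $\alpha$. The second main result computes it.

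\begin{theorem}\label{entropy}
Let $f$ be an orientation preserving homeomorphism of a compact connected orientable surface $\Sigma$ with $\chi(\Sigma)<0$, and let $\alpha_f$ be the induced automorphism of $\vn(\pi_1(\Sigma))$. Then
$$h(\alpha_f)=\frac{\vol(M_f)}{6\pi},$$
where $\vol(M_f)$ is the total volume of the hyperbolic pieces of the mapping torus. For any automorphism $\phi$ of a free group $F_n$, $2\le n<\infty$, the entropy of the induced automorphism of $\vn(F_n)$ is minus the $L^2$-torsion of $F_n\rtimes_\phi\bb Z$.
\end{theorem}

Microstates are due to Voiculescu \cite{V2,V3}, and $h$ is a dynamical relative of the $1$-bounded entropy of Jung and Hayes \cite{J2,Ha}. Theorem \ref{entropy} is a large-matrix counterpart of Pesin's entropy formula \cite{Pe}, and its upper bound follows the proof of Ruelle's inequality \cite{Ru}. A commutative precedent for an equality between entropy and $L^2$-torsion is the work of Li and Thom \cite{LT}.

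The closest earlier results for these von Neumann algebras use Fuglede--Kadison determinants to prove that a $1$-bounded entropy is \emph{finite} \cite{J3,Sh1,HJK}. We borrow from \cite{J3,HJK} the device of covering at a rapidly decreasing sequence of scales. Here it is used to obtain a \emph{lower} bound, and an exact value. Two points make this possible. Jensen's inequality controls the small singular values of the linearized dynamics uniformly in the length $K$ of the orbit (Lemma \ref{det}). The covering can therefore be continued to a scale exponentially small in $K$, where the dynamics is linear and the number of microstates is known.

We do not prove that $\vn(\Gamma)$ determines the volume without the subfactor. Remark \ref{open} describes what is missing.

\section{Preliminaries}\label{sec:prelim}

Let $\tr$ be the normalized trace on $M_d(\bb C)$, with associated norms $\|\cdot\|_1$ and $\|\cdot\|_2$, and let $\|\cdot\|$ be the operator norm. For a tuple $\xi=(\xi_i)$ of matrices put
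$$\|\xi\|_1=\sum\|\xi_i\|_1,\qquad \|\xi\|_2^2=\sum\|\xi_i\|_2^2,\qquad \|\xi\|=\max\|\xi_i\|.$$
The skew-hermitian matrices form a real Hilbert space $\fu(d)$ of dimension $d^2$. If $\dist$ is a pseudometric on a set $X$, then $\cov(X,\dist,\vp)$ denotes the least number of sets of diameter at most $\vp$ needed to cover $X$.

\begin{lemma}\label{cover}
There are an absolute constant $c_0$ and constants $c(n)$ with the following properties.
\begin{itemize}
\item[(a)] For $0<\vp\le1$, the group $U(d)$ is covered by $(c_0/\vp)^{d^2}$ sets of operator norm diameter at most $\vp$.
\item[(b)] An ellipsoid in $\bb R^D$ with semi-axes $e_i$ is covered by $c_0^D\prod\max(1,e_i/\vp)$ sets of diameter at most $\vp$.
\item[(c)] If $B$ is the operator norm unit ball of $\fu(d)^n$ and $S$ is a real linear operator on $\fu(d)^n$, then $SB$ is covered by $c(n)^{d^2}\det(1+S^*S)^{1/2}$ sets of operator norm diameter at most $1/2$.
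\item[(d)] Let $0<\vp\le b$. The set of $l$-tuples $\zeta$ with $\|\zeta\|\le b$ and $\|\zeta\|_1\le a$ is covered by $(d+1)^l(5b/\vp)^{4d^2a/\vp}$ sets of operator norm diameter at most $4\vp$.
\end{itemize}
\end{lemma}

\begin{proof}
In a normed space with unit ball $B$, a set $X$ is covered by at most $\vol(X+\frac\vp4B)/\vol(\frac\vp4B)$ sets of diameter at most $\vp$. This gives (b). It also gives (a), since the exponential map is a contraction from the ball of radius $\pi$ in $\fu(d)$ onto $U(d)$.

For (c), let $B_2$ be the unit ball for $\|\cdot\|_2$. Then $B\subset\sqrt nB_2$ and $SB_2+B_2\subset2(1+SS^*)^{1/2}B_2$. The usual bound for the norm of a Gaussian matrix shows that half of $B_2$ lies in a multiple of $B$ independent of $d$. Hence $\vol(B_2)/\vol(B)$ is at most exponential in $d^2$, and (c) follows.

For (d), discard the singular values which are at most $\vp$. What is left of $\zeta_i$ has rank $r_i$, where $\sum r_i\le da/\vp$, and equals $XY^*$ for $d\times r_i$ matrices $X,Y$ of norm at most $\sqrt b$. Each of $X,Y$ lies within $\vp/(2\sqrt b)$ of one of $(5b/\vp)^{2dr_i}$ such matrices. There are at most $(d+1)^l$ choices for the ranks.
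\end{proof}

From now on $G=\langle x_1,\dots,x_n\mid r\rangle$ is of one of two kinds:
\begin{itemize}
\item $r=1$ and $n\ge2$, in which case put $\delta=n$;
\item $n=2g\ge4$ and $r=[x_1,x_2]\cdots[x_{n-1},x_n]$, in which case put $\delta=n-1$.
\end{itemize}
Let $\phi$ be an automorphism of $F_n$ which fixes $r$. It induces an automorphism of $G$, also written $\phi$, and an automorphism $\alpha_\phi$ of $\vn(G)$. Up to an inner automorphism, each $\alpha_f$ in Theorem \ref{entropy} has this form: if $\Sigma$ is closed, isotope $f$ so that it fixes a disc pointwise. The letter $C$ will denote constants which depend only on $G$ and $\phi$.

For $w\in F_n$, let $\partial w=(\partial w/\partial x_j)_j$ be the row of Fox derivatives. Let $J_k$ be the matrix whose $i$th row is $\partial(\phi^k(x_i))$, and put $J=J_1$, $R=\partial r$. The chain rule gives
\begin{equation}\label{chain}
J_{k+1}=\phi^k(J)J_k,\qquad \phi(R)J=R.
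\end{equation}
We use the same letters for the images of these matrices over $\bb ZG$. Let $\Gamma_\phi=G\rtimes\langle t\rangle$, where $tgt^{-1}=\phi(g)$. Write $\Tr$ for the unnormalized trace on matrices over $\vn(\Gamma_\phi)$, and put
$$T=t^{-1}J,\qquad \kappa=\Tr\log|1-T|.$$
Thus $e^\kappa$ is the Fuglede--Kadison determinant of $1-T$. We shall see in Lemma \ref{q} that $\kappa\ge0$.

\begin{theorem}[L\"uck, L\"uck--Schick]\label{torsion}
The $L^2$-torsion of $\Gamma_\phi$ is $-\kappa$. If $\phi$ is induced by a homeomorphism $f$ as in Theorem \ref{entropy}, then $\kappa=\vol(M_f)/6\pi$.
\end{theorem}

Indeed, the $L^2$-chain complex of the mapping torus of the presentation complex is the cone of a chain map which is $1-T$ in degree one, and $1-t^{-1}$ in the other degrees. Since $1-t^{-1}$ has determinant $1$, the first assertion is the additivity of $L^2$-torsion \cite[Theorems 3.35 and 7.29]{Lu}. The second is the theorem of \cite{LS}; see also \cite[Theorem 4.3]{Lu}.

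Let $\Omega_d(m,\gamma)$ be the set of $U\in U(d)^n$ such that $|\tr w(U)-\tau(w)|<\gamma$ for every word $w$ of length at most $m$, where $\tau$ is the trace of $\vn(G)$. Define $\Phi:U(d)^n\to U(d)^n$ by $\Phi(U)_i=\phi(x_i)(U)$, and put
\begin{align*}
\dist_K(U,V)&=\max_{0\le k\le K}\|\Phi^kU-\Phi^kV\|_2,\\
H_K(\vp)&=\inf_{m,\gamma}\limsup_{d\to\infty}\frac1{d^2}\log\cov(\Omega_d(m,\gamma),\dist_K,\vp).
\end{align*}
The only fact needed about the abundance of microstates is the following.

\begin{theorem}[Voiculescu, Brown--Dykema--Jung]\label{dimension}
$$\limsup_{\sigma\to0}\frac{H_0(\sigma)}{\log(1/\sigma)}=\delta.$$
\end{theorem}

By Jung's covering formula \cite{J1}, the left side is the free entropy dimension of $x_1,\dots,x_n$. This is $n$ for a free group \cite{V2,V3} and $2g-1$ for a surface group \cite{BDJ}.

\section{The entropy of an automorphism}\label{sec:entropy}

Let $\cl N$ be a von Neumann algebra with a faithful normal tracial state $\tau$ and unitary group $\cl U$. A \emph{constraint} $\cl O$ consists of a finite set $E\subset\cl U$, an integer $m$ and a number $\gamma>0$. A \emph{microstate} for $\cl O$ is a map $\pi:\cl U\to U(d)$ such that
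$$|\tr(\pi(u_1)^{e_1}\cdots\pi(u_l)^{e_l})-\tau(u_1^{e_1}\cdots u_l^{e_l})|<\gamma
\qquad(u_i\in E,\ e_i=\pm1,\ l\le m).$$
Let $\Omega_d(\cl O)$ be the set of these maps. We say that a statement holds \emph{for good microstates} if it holds on $\Omega_d(\cl O)$ for some $\cl O$ and all large $d$, and we use the same phrase for the sets $\Omega_d(m,\gamma)$. For example, if $u\in\cl U$ and $P$ is a linear combination of words in elements of $\cl U$, then
\begin{equation}\label{approx}
\|u-P\|_2<\eta\quad\Longrightarrow\quad\|\pi(u)-P(\pi)\|_2<\eta\quad\text{for good microstates }\pi,
\end{equation}
because the square of each norm is a linear combination of traces of words.

For a finite set $F\subset\cl U$, put $\dist_F(\pi,\pi')=\max_{u\in F}\|\pi(u)-\pi'(u)\|_2$ and
$$H(F,\vp)=\inf_{\cl O}\limsup_{d\to\infty}\frac1{d^2}\log\cov(\Omega_d(\cl O),\dist_F,\vp).$$
Let $\alpha$ be a trace preserving automorphism of $\cl N$, and write $F^K_\alpha=\bigcup_{k=0}^K\alpha^k(F)$. Define
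$$h(\alpha,F)=\sup_{\vp>0}\limsup_{K\to\infty}\frac1KH(F^K_\alpha,\vp),\qquad h(\alpha)=\sup_Fh(\alpha,F).$$
The value is $-\infty$ if some constraint has no microstates for large $d$, and otherwise lies in $[0,\infty]$. No choices enter the definition, so $h$ is invariant under conjugacy.

\begin{proposition}\label{basic}
\begin{itemize}
\item[(a)] If $F$ generates $\cl N$, then $h(\alpha)=h(\alpha,F)$.
\item[(b)] $h(\alpha^L)=|L|\,h(\alpha)$ for every integer $L\ne0$.
\item[(c)] $h(\Ad w\circ\alpha)=h(\alpha)$ for every $w\in\cl U$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Given $F'$ and $\vp$, approximate each $u\in F'$ within $\vp/3$ in $\|\cdot\|_2$ by a linear combination of words in $F$. These finitely many expressions have a common Lipschitz constant $\ell$ on tuples of unitary matrices, independent of $d$. The same expressions approximate $\alpha^k(u)$ in terms of $\alpha^k(F)$. By (\ref{approx}), $H((F')^K_\alpha,\vp)\le H(F^K_\alpha,\vp/3\ell)$ for all $K$.

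(b) If $L>0$ and $F'=F^{L-1}_\alpha$, then $(F')^K_{\alpha^L}=F_\alpha^{KL+L-1}$. Since $H(F,\vp)$ increases with $F$, the result follows for $L>0$. For $L=-1$, use $H(\alpha(F),\vp)=H(F,\vp)$.

(c) Let $\beta=\Ad w\circ\alpha$, so that $\beta^k=\Ad w_k\circ\alpha^k$ for certain unitaries $w_k$. Fix $F$, $\vp\le1$ and $L$, and put $F'=F_\beta^{L-1}$. For $0\le s<L$,
$$\beta^{jL+s}(u)=w_{jL}\,\alpha^{jL}(\beta^s(u))\,w_{jL}^*.$$
It follows from (\ref{approx}) and Lemma \ref{cover}(a) that
$$H(F^K_\beta,\vp)\le H((F')^K_\alpha,\vp/4)+(K/L+1)\log(4c_0/\vp).$$
Divide by $K$, and let $K$ and then $L$ tend to infinity. This gives $h(\beta)\le h(\alpha)$, and the situation is symmetric.
\end{proof}

The next result is the analogue of the compression formula for $1$-bounded entropy \cite{Ha}. It is needed in Theorem \ref{main} only when $p\ne1$.

\begin{proposition}\label{corner}
Let $\cl N$ be a $\tto$ factor and let $p$ be a nonzero projection fixed by $\alpha$. Then the restriction $\alpha_p$ of $\alpha$ to $p\cl Np$ satisfies $h(\alpha_p)=\tau(p)^{-2}h(\alpha)$.
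\end{proposition}

\begin{proof}
Choose unitaries $v_1,\dots,v_l$ and projections $p_i\le p$ with $\sum v_ip_iv_i^*=1$. Every unitary of $\cl N$ is a sum of $4l^2$ terms $c\,v_ibv_{i'}^*$, where $|c|\le1$ and $b$ is a unitary of $p\cl Np$. Fix $F$, $\vp\le1$ and $L$, and let $F'$ be the finite set of unitaries $b$ needed to express the elements of $F^{L-1}_\alpha$.

Let $d'=\lfloor\tau(p)d\rfloor$ and let $P$ be the projection of $\bb C^d$ onto $\bb C^{d'}$. For a good microstate $\pi$ of $\cl N$, there is a unitary $W$ such that $W^*\pi(2p-1)W$ is close to $2P-1$ in $\|\cdot\|_2$. Let $\pi'(b)\in U(d')$ be a unitary polar part of $PW^*\pi(b+1-p)WP$. Then $\pi'$ is a microstate of $p\cl Np$, as good as we please if $\pi$ is good enough. By (\ref{approx}), for $u\in F$, $0\le s<L$ and $jL+s\le K$, the matrix $\pi(\alpha^{jL+s}(u))$ is close to a sum of $4l^2$ terms
$$c\,\pi(\alpha^{jL}(v_i))\,W\bigl(\pi'(\alpha^{jL}(b))\oplus0\bigr)W^*\,\pi(\alpha^{jL}(v_{i'}))^*,\qquad b\in F'.$$
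Specify each factor to within $\vp'=\vp/(40l^2)$. This gives
$$H(F_\alpha^K,\vp)\le\tau(p)^2H((F')_{\alpha_p}^K,\vp')+\bigl(1+l(K/L+1)\bigr)\log(c_0/\vp'),$$
and therefore $h(\alpha)\le\tau(p)^2h(\alpha_p)$.

For the reverse inequality, let $\beta=\mathrm{id}\otimes\alpha_p$, acting on $M_l(\bb C)\otimes p\cl Np$. A good microstate $\pi$ of $p\cl Np$ gives a good microstate of this algebra, of size $ld$, which sends $1\otimes b$ to $1\otimes\pi(b)$. To define it on any other unitary, write the entries as linear combinations of unitaries, apply $\pi$, and take a polar part. Thus $h(\beta)\ge l^{-2}h(\alpha_p)$.

Put $y_i=v_ip_i$. The map $x\mapsto(y_i^*xy_j)_{ij}$ identifies $\cl N$ with a corner of $M_l(\bb C)\otimes p\cl Np$ of normalized trace $(l\tau(p))^{-1}$. If $z$ is a unitary extending the partial isometry $(y_i^*\alpha(y_j))_{ij}$, then $\Ad z\circ\beta$ restricts to $\alpha$ on this corner. Proposition \ref{basic}(c) and the first inequality give $h(\beta)\le(l\tau(p))^{-2}h(\alpha)$.
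\end{proof}

\section{Determinants over a finite interval of time}

We return to the notation of Section \ref{sec:prelim}. Let $q\in M_n(\vn(G))$ be the projection onto the kernel of $R$. Functions of an operator which lives on the range of a projection are always taken on that range.

\begin{lemma}\label{q}
We have $\Tr q=\delta$, $Tq=qTq$, and $R^*R\ge c(1-q)$ for some $c>0$. Moreover
$$\Tr\log|q-Tq|=\kappa\ge0.$$
\end{lemma}

\begin{proof}
The function $z\mapsto\Tr\log|1-zT|$ is subharmonic \cite{Br} and vanishes at $0$. It depends only on $|z|$, since multiplying $t$ by a scalar of modulus one defines an automorphism of $\vn(\Gamma_\phi)$ which fixes $\vn(G)$. Hence $\kappa\ge0$.

If $G$ is free, then $R=0$ and $q=1$, and there is nothing more to prove. Otherwise the first two entries of $R$ are $1-a$ and $(1-b)x_1$, where $a=x_1x_2x_1^{-1}$ and $b=(x_1x_2)x_1^{-1}(x_1x_2)^{-1}$. These elements generate a conjugate of the nonamenable group $\langle x_1,x_2\rangle$. By Kesten's criterion, $RR^*\ge(1-a)(1-a)^*+(1-b)(1-b)^*$ is invertible. This gives $c$, and shows that $\Tr q=n-1$.

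By (\ref{chain}), $RT=t^{-1}R$. Thus $Tq=qTq$, and $R$ implements a similarity between $(1-q)(1-T)(1-q)$ and $1-t^{-1}$, which has determinant $1$. The determinant of a block triangular operator is the product of those of its diagonal blocks \cite[Proposition 2.24]{HS}, and the last equality follows.
\end{proof}

Put $Y_K=\sum_{k=0}^KJ_k^*J_k$, where $J_0=1$. The linearized equations for an orbit of length $K$ are given by the following matrix $D_K$ over the group ring:
$$D_K(\xi_0,\dots,\xi_K)=\Bigl(\bigl(\xi_{k+1}-\phi^k(J)\xi_k\bigr)_{0\le k<K},\ \bigl(\phi^k(R)\xi_k\bigr)_{0\le k\le K}\Bigr).$$

\begin{lemma}\label{det}
\begin{itemize}
\item[(a)] $\limsup_K\frac1K\Tr\log Y_K\le2\kappa$.
\item[(b)] $\Tr\log(qY_Kq)\ge2K\kappa$ for all $K\ge1$.
\item[(c)] There are increasing functions $\nu_K$ and $\omega$ on $(0,\infty)$, with $\omega(\lambda)\to0$ as $\lambda\to0$, such that
$$\int_0^\lambda\nu_K(s)\,\frac{ds}s\le K\omega(\lambda)\qquad(K\ge1,\ \lambda>0)$$
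and
$$\Tr 1_{[0,\lambda]}(|D_K|)\le\delta+\nu_K(C\lambda)\qquad(K\ge1,\ 0<\lambda\le\sqrt c/2).$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ell^2(\Gamma_\phi)=\bigoplus_kt^{-k}\ell^2(G)$, so that a vector in $\ell^2(\Gamma_\phi)^n$ becomes a sequence $(\xi_k)_{k\in\bb Z}$ in $\ell^2(G)^n$. Then $q$ acts on the $k$th term by $\phi^k(q)$, and
$$((1-T)\xi)_{k+1}=\xi_{k+1}-\phi^k(J)\xi_k.$$
Let $P$ be the projection onto the terms with $1\le k\le K$, and let $\Tr_G$ be the canonical trace on the commutant of the right action of $G$. For $X\in M_n(\vn(\Gamma_\phi))$ we have $\Tr_G(PXP)=K\Tr X$.

The operator $E=P(1-T)$ involves only the terms with $0\le k\le K$, and as an operator on those terms it is the first component of $D_K$. Let $E_q$ be its restriction to the range of $q$. Then
$$EE^*=PAP,\qquad E_qE_q^*=PA_qP,$$
where $A=(1-T)(1-T)^*$ and $A_q=(q-Tq)(q-Tq)^*$. By Lemma \ref{q}, $\Tr\log A=\Tr\log A_q=2\kappa$.

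Put $b\,\xi_0=(J_1\xi_0,\dots,J_K\xi_0)$. By (\ref{chain}), $E(\xi_0,b\,\xi_0)=0$. Hence $E(\xi_0,\xi')=L(\xi'-b\,\xi_0)$, where $L$ is block triangular with identity diagonal. So $EE^*=L(1+bb^*)L^*$ has the same determinant as $1+b^*b=Y_K$. The same argument applies to $E_q$. Thus
\begin{equation}\label{detid}
\Tr_G\log(PAP)=\Tr\log Y_K,\qquad\Tr_G\log(PA_qP)=\Tr\log(qY_Kq).
\end{equation}

Since $A$ shifts the index $k$ by at most one, $\frac1K\Tr_Gf(PAP)\to\Tr f(A)$ for every polynomial $f$, and hence for every continuous $f$. Take $f(s)=\log(s+\eta)$ and let $\eta\to0$ to obtain (a).

If $f$ is convex and continuous, Jensen's inequality for traces \cite{BK} gives
\begin{equation}\label{jensen}
\Tr_Gf(PA_qP)\le\Tr_G(Pf(A_q)P)=K\Tr f(A_q).
\end{equation}
By monotone convergence this also holds for $f(s)=-\log s$ and for $f(s)=\log^+(\lambda^2/s)$. The first choice, with (\ref{detid}), proves (b).

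Put $\nu_K(\lambda)=\Tr_G1_{[0,\lambda^2]}(PA_qP)$ and $\omega(\lambda)=\frac12\Tr\log^+(\lambda^2/A_q)$. Then $\omega(\lambda)\to0$, because $\log A_q$ is integrable. The second choice of $f$ in (\ref{jensen}) is the integral inequality in (c).

Finally, let $\xi$ lie in the range of $1_{[0,\lambda]}(|D_K|)$, where $\lambda\le\sqrt c/2$. By Lemma \ref{q}, $\|(1-q)\xi\|\le c^{-1/2}\lambda\|\xi\|$. Hence $\|q\xi\|\ge\frac12\|\xi\|$ and $\|E_qq\xi\|\le C\lambda\|q\xi\|$. It follows that
$$\Tr1_{[0,\lambda]}(|D_K|)\le\Tr_G1_{[0,C\lambda]}(|E_q|).$$
The domain of $E_q$ has dimension $(K+1)\delta$ and its target has dimension $K\delta$, so the right side equals $\delta+\nu_K(C\lambda)$.
\end{proof}

\section{The entropy of a monodromy}

In view of Theorem \ref{torsion} and Proposition \ref{basic}(c), Theorem \ref{entropy} is a consequence of the following result, whose proof occupies this section.

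\begin{theorem}\label{formula}
$h(\alpha_\phi)=\kappa$.
\end{theorem}

We begin by expressing the entropy in terms of the map $\Phi$.

\begin{lemma}\label{translate}
$h(\alpha_\phi)=\sup_{\vp>0}\limsup_K\frac1KH_K(\vp)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{basic}(a) with $F=\{x_1,\dots,x_n\}$. If $\pi$ is a good microstate of $\vn(G)$, then $U=(\pi(x_j))_j$ is a good microstate of $G$. By (\ref{approx}), $\pi(\phi^k(x_j))$ is as close as we please to $(\Phi^kU)_j$ for $k\le K$.

Conversely, given a constraint $\cl O$, every good $U$ arises from some $\pi\in\Omega_d(\cl O)$. For by Kaplansky's density theorem, each of the other unitaries $u$ occurring in $\cl O$ is approximated in $\|\cdot\|_2$ by the image of $\exp(iP_u)$, for some self-adjoint $P_u\in\bb CF_n$, and we may put $\pi(u)=\exp(iP_u(U))$. The two pseudometrics agree up to a factor $\sqrt n$ and an arbitrarily small additive error.
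\end{proof}

For $U\in U(d)^n$ and a matrix $X$ over $\bb RF_n$, let $X(U)$ be the real linear operator obtained by letting each $g\in F_n$ act on $\fu(d)$ through conjugation by $g(U)$. This conjugation has trace $d^2|\tr g(U)|^2$. Consequently, for every continuous $f$ and every $\eta>0$,
\begin{equation}\label{spectral}
\Bigl|\frac1{d^2}\operatorname{Trace}f\bigl(X(U)^*X(U)\bigr)-\Tr f(X^*X)\Bigr|<\eta\quad\text{for good microstates }U.
\end{equation}
On the right, $X$ is regarded as a matrix over $\vn(G)$.

For $U,V\in U(d)^n$, put $\xi=(V_jU_j^*-1)_j$, and let $\theta\in\fu(d)^n$ be its skew-hermitian part.

\begin{lemma}\label{taylor}
Let $w$ be a word of length at most $\ell$, where $\ell\ge1$, and let $z$ be either $w(V)w(U)^*-1-\partial w(U)\theta$ or a component of $\xi-\theta$. Then
$$\|z\|\le2\ell^2\|V-U\|^2,\qquad\|z\|_1\le2\ell^2\|V-U\|_2^2.$$
\end{lemma}

\begin{proof}
Since $V_jU_j^*$ is unitary, $\xi_j-\theta_j=-\frac12\xi_j\xi_j^*$. The map $w\mapsto w(V)w(U)^*-1$ is a cocycle for the representation $g\cdot y=g(V)yg(U)^*$. Its value at $w$ is therefore a sum of at most $\ell$ terms $\pm g(V)\xi_jg(U)^*$, one for each term $\pm g$ of $\partial w/\partial x_j$. Replace $g(V)$ by $g(U)$ and $\xi_j$ by $\theta_j$. Since $g(V)-g(U)$ is bounded by $\ell$ times $V-U$, in either $\|\cdot\|$ or $\|\cdot\|_2$, H\"older's inequality gives both estimates.
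\end{proof}

\begin{proposition}\label{upper}
$h(\alpha_\phi)\le\kappa$.
\end{proposition}

\begin{proof}
Fix $L$ and put $\Psi=\Phi^L$. In this proof diameters refer to the operator norm. Suppose that $X\subset U(d)^n$ has diameter at most $\vp$, and choose $U\in X$. For $V\in X$ we have $\|\theta\|\le\vp$, and by Lemma \ref{taylor}
$$\bigl\|\bigl(\Psi(V)_j\Psi(U)_j^*-1\bigr)_j-J_L(U)\theta\bigr\|\le\vp/4$$
provided that $\vp$ is small enough, depending only on $L$. By Lemma \ref{cover}(c), $\Psi(X)$ is covered by
$$c(n)^{d^2}\det\bigl(1+J_L(U)^*J_L(U)\bigr)^{1/2}$$
sets of diameter at most $\vp$.

Now fix $K$. Cover $\Omega_d(m,\gamma)$ using Lemma \ref{cover}(a), and subdivide $K$ times in succession by the preceding observation. Each base point has the form $U=\Psi^i(U_0)$, with $i<K$ and $U_0\in\Omega_d(m,\gamma)$. Then $J_L(U)=\phi^{iL}(J_L)(U_0)$, and $\phi^{iL}(J_L)$ has the same singular value distribution as $J_L$. Hence, by (\ref{spectral}), the good microstates are covered by
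$$(c_0/\vp)^{nd^2}\exp\Bigl(Kd^2\bigl(C+\tfrac12\Tr\log(1+J_L^*J_L)\bigr)\Bigr)$$
sets whose images under $\Psi^0,\dots,\Psi^K$ all have diameter at most $\vp$. The constant $C$ does not depend on $L$. Apply Lemma \ref{translate} to $\phi^L$ to obtain
$$L\,h(\alpha_\phi)=h(\alpha_\phi^L)\le C+\tfrac12\Tr\log Y_L.$$
Divide by $L$ and use Lemma \ref{det}(a).
\end{proof}

For the lower bound we must show that a set of microstates whose orbits stay close together is small. It is convenient to use the weaker pseudometric
$$\dist'_K(U,V)=\Bigl(\frac1{K+1}\sum_{k=0}^K\|\Phi^kU-\Phi^kV\|_2^2\Bigr)^{1/2}\le\dist_K(U,V).$$
In the next two lemmas the required goodness of the microstates may depend on $K$ and $s$, but the constants do not. Having fixed $U$, we write $\xi_k(V)$ and $\theta_k(V)$ for the tuples $\xi$ and $\theta$ associated with the pair $\Phi^kU$, $\Phi^kV$. Note that
\begin{equation}\label{isom}
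\|\xi_k(V)-\xi_k(V')\|_2=\|\Phi^kV-\Phi^kV'\|_2.
\end{equation}

\begin{lemma}\label{step}
There is $s_*>0$ with the following property. Let $K\ge1$ and $0<s\le s_*$, and let $X$ be a set of good microstates of $\dist'_K$-diameter at most $s$. Then
$$\frac1{d^2}\log\cov(X,\dist'_K,s^{6/5})\le\frac\delta5\log\frac1s+C+C\bigl(\nu_K(Cs^{1/4})+Ks^{1/2}\bigr)\log\frac1s.$$
\end{lemma}

\begin{proof}
Fix $U\in X$. For $V\in X$ put $\boldsymbol\xi(V)=(\xi_k(V))_{k=0}^K$ and $\boldsymbol\theta(V)=(\theta_k(V))_{k=0}^K$. Both have $\|\cdot\|_2$-norm at most $s\sqrt{K+1}$. Consider the tuple of remainders
$$\zeta(V)=\bigl(D_K(U)\boldsymbol\theta(V),\ \boldsymbol\xi(V)-\boldsymbol\theta(V)\bigr).$$
We claim that
\begin{equation}\label{remainder}
\|\zeta(V)\|\le C,\qquad\|\zeta(V)\|_1\le CKs^2.
\end{equation}
For the terms $\theta_{k+1}-J(\Phi^kU)\theta_k$, apply Lemma \ref{taylor} to the words $\phi(x_i)$ at the pair $\Phi^kU$, $\Phi^kV$, and take skew-hermitian parts. For the terms $R(\Phi^kU)\theta_k$, apply it to the word $r$. Here we use that $\phi$ fixes $r$, so that $r(\Phi^kV)r(\Phi^kU)^*=r(V)r(U)^*$, which is within $s^2$ of $1$ in $\|\cdot\|_1$ for good microstates. The terms $\xi_k-\theta_k$ are also covered by Lemma \ref{taylor}. Summing over $k$ proves (\ref{remainder}).

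By Lemma \ref{cover}(d) with $\vp=s^{3/2}$, we may divide $X$ into at most
$$\exp\bigl(d^2(1+CKs^{1/2}\log(1/s))\bigr)$$
pieces, on each of which $\zeta$ varies by at most $Cs^{3/2}\sqrt{K+1}$ in $\|\cdot\|_2$.

Let $Q$ be the spectral projection of $|D_K(U)|$ for the interval $[0,s^{1/4}]$. On each piece, $(1-Q)\boldsymbol\theta$ varies by at most $Cs^{5/4}\sqrt{K+1}$. By (\ref{spectral}) and Lemma \ref{det}(c), the rank of $Q$ is at most
$$d^2\Bigl(\delta+\nu_K(Cs^{1/4})+\frac1{\log(1/s)}\Bigr).$$
By Lemma \ref{cover}(b), each piece splits into $(2c_0s^{-1/5})^{\operatorname{rank}Q}$ parts on which $Q\boldsymbol\theta$ varies by at most $\frac12s^{6/5}\sqrt{K+1}$. On such a part, $\boldsymbol\xi$ varies by at most $(\frac12s^{6/5}+Cs^{5/4})\sqrt{K+1}$. If $s_*$ is small, then (\ref{isom}) shows that the part has $\dist'_K$-diameter at most $s^{6/5}$.
\end{proof}

At a scale exponentially small in $K$, the whole orbit depends almost linearly on its initial point. This is where $\kappa$ appears.

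\begin{lemma}\label{linear}
There is $\Lambda\ge2$ with the following property. Let $K\ge2$ and $0<s\le\Lambda^{-5K}$, and let $X$ be a set of good microstates of $\dist'_K$-diameter at most $s$. Then
$$\frac1{d^2}\log\cov(X,\dist_0,s^{6/5})\le\frac\delta5\log\frac1s-K\kappa+C\log K.$$
\end{lemma}

\begin{proof}
Fix $U\in X$, and this time put
$$\zeta(V)=\Bigl(\bigl(\theta_k(V)-J_k(U)\theta_0(V)\bigr)_{k=1}^K,\ R(U)\theta_0(V),\ \xi_0(V)-\theta_0(V)\Bigr).$$
The lengths of the words $\phi^k(x_i)$ grow at most exponentially, and $\|\xi_0(V)\|_2^2\le(K+1)s^2$. By Lemma \ref{taylor}, we may choose $\Lambda$ so large that
$$\|\zeta(V)\|\le\Lambda^K,\qquad\|\zeta(V)\|_1\le\Lambda^Ks^2,\qquad\|Y_K\|\le\Lambda^K.$$
As $\Lambda^K\le s^{-1/5}$, Lemma \ref{cover}(d) divides $X$ into $e^{Cd^2}$ pieces on each of which $\zeta$ varies by at most $4s^{3/2}$ in operator norm.

Let $V,V'$ lie in one piece, and put $\theta=\theta_0(V)-\theta_0(V')$. By (\ref{isom}),
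$$\sum_{k=0}^K\|J_k(U)\theta\|_2^2\le CKs^2,\qquad\|R(U)\theta\|_2^2\le Cs^3.$$
Thus $\theta_0$ maps each piece into a translate of the ellipsoid
$$\{\theta:\langle Y(U)\theta,\theta\rangle\le CKs^2\},\qquad\text{where }Y=Y_K+s^{-1}R^*R\ge1.$$
Put $a=s^{-2/5}$. By Lemma \ref{cover}(b) and (\ref{spectral}), this ellipsoid is covered by
\begin{equation}\label{ellipsoid}
\exp\Bigl(d^2\bigl(C\log K+\tfrac12\Tr\log^+(a/Y)\bigr)\Bigr)
\end{equation}
sets of diameter at most $\frac12s^{6/5}$. Since $\xi_0-\theta_0$ varies by at most $Cs^{3/2}$ on each piece, the corresponding subsets of $X$ have $\dist_0$-diameter at most $s^{6/5}$, if $\Lambda$ is large.

It remains to estimate (\ref{ellipsoid}). We have $Y_K\ge\frac12qY_Kq-\|Y_K\|(1-q)$ and $\|Y_K\|\le a$. If $\Lambda$ is large, then $c/s\ge2a$, and Lemma \ref{q} gives
$$Y\ge\tfrac12qY_Kq+a(1-q).$$
The function $y\mapsto\log^+(a/y)$ is decreasing. Therefore, by Lemma \ref{det}(b),
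$$\Tr\log^+(a/Y)\le\delta\log(2a)-\Tr\log(qY_Kq)\le\frac{2\delta}5\log\frac1s+C-2K\kappa.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
By Proposition \ref{upper}, it is enough to prove that $h(\alpha_\phi)\ge\kappa$. Fix $\vp\in(0,1/3)$ with $\vp^{5/6}\le s_*$. Let $\sigma$ be much smaller than $\vp$, and put
$$K=\Bigl\lfloor\frac{\log(1/\sigma)}{6\log\Lambda}\Bigr\rfloor,\qquad s_0=\sigma^{5/6},\qquad s_{j+1}=s_j^{5/6}.$$
Then $s_0\le\Lambda^{-5K}$. Let $N$ be the first index with $s_N\ge\vp$. Then $s_N\le\vp^{5/6}$ and $N\le C\log K$.

Let $X$ be a set of good microstates of $\dist_K$-diameter at most $\vp$. Apply Lemma \ref{step} successively with $s=s_N,\dots,s_1$, and then Lemma \ref{linear} with $s=s_0$. The result is a covering of $X$ by sets of $\dist_0$-diameter at most $\sigma$.

We add up the resulting estimates. Since $\frac15\log(1/s_j)=\log(s_j/s_j^{6/5})$, the leading terms telescope:
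$$\sum_{j=0}^N\frac\delta5\log\frac1{s_j}=\delta\log\frac{s_N}\sigma\le\delta\log\frac1\sigma.$$
Since $\nu_K$ is increasing and $\log(s_{j+1}^{1/4}/s_j^{1/4})=\frac1{24}\log(1/s_j)$, Lemma \ref{det}(c) gives
$$\sum_{j=1}^N\nu_K(Cs_j^{1/4})\log\frac1{s_j}\le24\int_0^{Cs_{N+1}^{1/4}}\nu_K(\lambda)\,\frac{d\lambda}\lambda\le24K\omega(C\vp^{1/6}).$$
Also $\sum_js_j^{1/2}\log(1/s_j)\le C\sum_js_j^{1/3}\le C\vp^{1/4}$. These bounds hold for every such $X$, and only finitely many goodness conditions have been imposed. Hence
$$H_0(\sigma)\le H_K(\vp)+\delta\log\frac1\sigma-K\kappa+CK\bigl(\omega(C\vp^{1/6})+\vp^{1/4}\bigr)+C\log K.$$

Now $\log(1/\sigma)\le CK$. By Theorem \ref{dimension}, there is a sequence $\sigma\to0$ along which $H_0(\sigma)-\delta\log(1/\sigma)=o(K)$. It follows that
$$\limsup_{K\to\infty}\frac1KH_K(\vp)\ge\kappa-C\bigl(\omega(C\vp^{1/6})+\vp^{1/4}\bigr).$$
Let $\vp\to0$ and apply Lemma \ref{translate}.
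\end{proof}

\section{The volume of a hyperbolic $3$-manifold}

Let $M$ be a hyperbolic $3$-manifold of finite volume, and let $G$ be a virtual fibre group in $\Gamma=\pi_1(M)$. Put $\cl N=\vn(G)$ and $\cl M=\vn(\Gamma)$. By definition there is a subgroup $\Gamma'=G\rtimes\langle t\rangle$ of finite index in $\Gamma$, corresponding to a fibred cover. By Theorem \ref{entropy},
\begin{equation}\label{cover-volume}
h(\Ad t|_{\cl N})=[\Gamma:\Gamma']\,\frac{\vol(M)}{6\pi}.
\end{equation}
The next result expresses the volume in terms of the pair $\cl N\subset\cl M$ alone.

\begin{proposition}\label{intrinsic}
Let $u$ be any unitary in $\cl M$ which normalizes $\cl N$ and is such that $W^*(\cl N,u)$ has finite index in $\cl M$. Then
$$\vol(M)=6\pi\,\frac{h(\Ad u|_{\cl N})}{[\cl M:W^*(\cl N,u)]}.$$
\end{proposition}

\begin{proof}
The centralizer of a nontrivial element of $\Gamma$ is virtually abelian, and $G$ is not. So every nontrivial element has infinitely many conjugates under $G$, and $\cl N'\cap\cl M=\bb C$. By \cite[\S6]{SWW}, $u=wg$, where $w$ is a unitary in $\cl N$ and $g\in\Gamma$ normalizes $G$. Thus $W^*(\cl N,u)=\vn(\Gamma'')$, where $\Gamma''=\langle G,g\rangle$ has finite index in $\Gamma$.

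Both $\Gamma'/G$ and $\Gamma''/G$ are infinite cyclic. Hence
$$\Gamma'\cap\Gamma''=\langle G,g^a\rangle=\langle G,t^b\rangle$$
for some $a,b\ge1$. It follows that $g^a\in Gt^{\pm b}$ and $a[\Gamma:\Gamma'']=b[\Gamma:\Gamma']$. By Proposition \ref{basic}(b),(c), $a\,h(\Ad u|_{\cl N})=b\,h(\Ad t|_{\cl N})$. Now use (\ref{cover-volume}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use the notation above for $M_1$. Since $\cl N$ is a factor, there is a unitary $w\in\cl N$ such that $u=wt$ commutes with $p$. Then $up$ normalizes $p\cl Np$, and $W^*(p\cl Np,up)=p\vn(\Gamma')p$ has index $[\Gamma:\Gamma']$ in $p\cl Mp$. By Propositions \ref{basic}(c) and \ref{corner}, and (\ref{cover-volume}),
$$6\pi\,\frac{h(\Ad(up)|_{p\cl Np})}{[p\cl Mp:W^*(p\cl Np,up)]}=\frac{\vol(M_1)}{\tau(p)^2}.$$
Transport $up$ to $\vn(\Gamma_2)$ by the given isomorphism. Proposition \ref{intrinsic} shows that the left side is $\vol(M_2)$.
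\end{proof}

By \cite{OA2,Sh2}, the factors $\vn(\pi_1(\Sigma))$ and all their amplifications may be identified with $\vn(F_2)$. The preceding results therefore distinguish automorphisms of this one factor.

\begin{corollary}
If two pseudo-Anosov homeomorphisms, possibly of different surfaces, induce outer conjugate automorphisms of $\vn(F_2)$, then their mapping tori have the same volume. Every positive real number is the entropy of an automorphism of $\vn(F_2)$.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{entropy} and Proposition \ref{basic}(c). For the second, start with a pseudo-Anosov automorphism, whose entropy is finite and nonzero. By Proposition \ref{corner}, its amplification by $s>0$ has $s^{-2}$ times that entropy.
\end{proof}

\begin{remark}\label{open}
Suppose that $M$ itself fibres, with monodromy $\phi$. A microstate of $\vn(\Gamma)$ is essentially a microstate $U$ of $G$ for which $\Phi(U)$ is close to a unitary conjugate of $U$. So the $1$-bounded entropy of $\vn(\Gamma)$ counts approximate \emph{fixed points} of $\Phi$ modulo conjugation, whereas Theorem \ref{formula} counts long \emph{orbits}. It is known that the former is not $+\infty$ \cite{Sh1}. It is natural to conjecture that it too equals $\vol(M)/6\pi$, which would remove the subfactor from Theorem \ref{main} for fibred manifolds. The methods of this article do not prove this.
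\end{remark}

\end{document}
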